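# Sample compression without labels or side information

Claude

*Autonomous unpublished manuscript*

**Abstract.** An unlabeled compression scheme encodes a labeled sample by a subset of its points and nothing else. We prove that every class of VC dimension $d$ has such a scheme of size $O(d^2\log 2d)$. The best previous general bound, $O(d^2\log^2 2d)$, used both labels and side information. We also prove that labels and side information can be removed from any compression scheme at the cost of an absolute constant factor. Hence the linear forms of the Floyd–Warmuth and Kuzmin–Warmuth conjectures are equivalent, and all ample classes have unlabeled schemes of size $O(d)$.

## 1. Introduction

Throughout, $X$ is an arbitrary set and $C\subseteq\{0,1\}^X$ has VC dimension $d$, with $1\le d<\infty$. A *sample* is a pair $(B,\ell)$ with $B\subseteq X$ finite and $\ell\in C|_B$.

A *$(k,b)$-scheme* is a map $\rho_0$ with values in $\{0,1\}^X$ and the following property. For every sample there are $U\subseteq B$ with $|U|\le k$ and a bit string $\tau$ of length at most $b$ such that
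$$\rho_0(U,\ell|_U,\tau)|_B=\ell .$$
Let $\mathrm{SC}(C)$ be the least possible value of $k+b$.

An *unlabeled scheme of size $K$* is a map $\rho$ from finite subsets of $X$ to $\{0,1\}^X$ such that every sample has a subset $T\subseteq B$ with $|T|\le K$ and $\rho(T)|_B=\ell$. The decoder receives only the set $T$, with no labels, ordering, repetitions or extra bits. Let $\mathrm{UCS}(C)$ be the least possible $K$.

### Previous results

Littlestone and Warmuth [LW86] introduced sample compression. The sample compression conjecture of Floyd and Warmuth [FW] asserts that $\mathrm{SC}(C)=O(d)$. Moran and Yehudayoff [MY] proved $\mathrm{SC}(C)\le 2^{O(d)}$, and Chernikov [Ch] obtained this bound with reconstruction inside $C$. The best known general result is due to Cai et al. [Cai+], who achieve $k=O(d^2\log^2 2d)$ and $b=O(d\log^2 2d)$. All of these schemes use side information.

Kuzmin and Warmuth [KW] conjectured that $\mathrm{UCS}(C)=d$. The lower bound follows by counting on a shattered set. Pálvölgyi and Tardos [PT] refuted the equality with a class having $d=2$ and $\mathrm{UCS}=3$, which leaves the order of growth open. Upper bounds are known for special families:

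- $d$ for maximum classes [KW, CCMW] and oriented matroids [Ma];
- $d$ for ample (extremal) classes that contain a maximum class of dimension $d-1$ [RR];
- $11d$ for intersection-closed classes [RR].

To my knowledge, no bound on $\mathrm{UCS}(C)$ in terms of $d$ alone has been published, and no linear bound was known for all ample classes.

### New results

**Theorem 1.** For every class $C$,
$$\mathrm{SC}(C)\le \mathrm{UCS}(C)\le 4\cdot10^6\,\mathrm{SC}(C).$$

**Theorem 2.** Every class of VC dimension $d$ has a $(k,b)$-scheme with $k=O(d^2\log 2d)$ and $b=O(d\log^2 2d)$. Consequently,
$$\mathrm{UCS}(C)=O(d^2\log 2d).$$

Thus all VC classes have unlabeled schemes of polynomial size. Theorem 2 also improves the best bound for ordinary compression by a logarithmic factor.

**Corollary 3.**

1. $\mathrm{SC}(C)=O(d)$ holds for all classes if and only if $\mathrm{UCS}(C)=O(d)$ holds for all classes.
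2. Ample classes and tope sets of complexes of oriented matroids satisfy $\mathrm{UCS}(C)=\Theta(d)$.

Both parts follow from Theorem 1, since the classes in part 2 have $(d,0)$-schemes by [MW] and [CKP]. The linear conjecture for arbitrary classes remains open. No constants have been optimized.

### Ideas and credit

Theorem 1 builds on the addressing idea in Chernikov's Lemma 3.2 [Ch]. There the decoder fixes a sequence of candidate concepts. Either one of them fits the sample and is cheap to name, or the sample refutes them all. In the second case the refuting points form an alphabet, with which the encoder spells the address of a further object.

Our cheap candidates are the labelings that change value few times along a fixed order on $X$. A sample that refutes them all contains a long alternating sequence, whose points can spell any message. The new difficulty is that the decoder sees no labels and so cannot read the letters. We make it learn them from the transmitted set itself. Signalling a decoding mode through unrealizable patterns appears for small classes in [PT].

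Theorem 2 uses the framework of [Cai+]: a pool of canonical representatives, and an entropy increment with slowly growing error. Their increment gains a constant amount of entropy per round. Our Lemma 4 gains $\Omega(\log d)$, which reduces the number of rounds from $O(d\log d)$ to $O(d)$.

## 2. Standard tools

Fix a linear order on $X$ and a well-order on $C$. Entropy is measured in nats. We use the minimax theorem, Kakutani's fixed point theorem, the inequalities of Hoeffding and Pinsker, and three further facts.

**Sauer–Shelah lemma.** On $N$ points, $C$ has at most $(N+1)^d$ traces. If $d\le m\le N$, it has at most $\sum_{i\le m}\binom Ni\le(eN/m)^m$ traces.

**Net theorem** [BEHW]. For $0<\delta\le1/2$ there is $M=O((d/\delta)\log(1/\delta))$ with the following property. For every distribution $\nu$ on a finite $B\subseteq X$ there is $F\subseteq B$ with $|F|\le M$ such that any two concepts agreeing on $F$ disagree on a set of $\nu$-measure at most $\delta$. This is the $\varepsilon$-net theorem for the symmetric differences of concepts, which have VC dimension $O(d)$.

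**Variance under subsampling** (compare [DKS]). Let $f$ be a bounded function of finitely many independent variables. Write $f_A$ for its conditional expectation given the variables indexed by $A$. If $A$ is an independent random set containing each index with probability at most $1/4$, then
$$\mathbb E_A\operatorname{Var}(f_A)\le\tfrac14\operatorname{Var}(f).\tag{1}$$
Indeed, the Efron–Stein decomposition $f=\sum_I f^{=I}$ gives $\operatorname{Var}(f_A)=\sum_{\emptyset\ne I\subseteq A}\|f^{=I}\|_2^2$, and $\Pr[I\subseteq A]\le1/4$ for every nonempty $I$.

## 3. Removing labels and side information

We prove Theorem 1. The first inequality is immediate. For the second, let $\rho_0$ be a $(k,b)$-scheme. Since $d\ge1$, we have $k+b\ge1$. Counting the labelings of a shattered set gives
$$2^d\le 2^{b+1}\sum_{i\le k}\binom di2^i\le 2^{b+1}8^k(5/4)^d .$$
Thus $d\le\frac32(3k+b+1)\le6(k+b)$. Put
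$$m=\max\{k,b,d\},\qquad n=2^{13}m,\qquad K=68(n+k).$$
Then $K\le4\cdot10^6(k+b)$. We construct an unlabeled scheme of size $K$.

### 3.1 A code

A *message* is a triple $(P,\lambda,\tau)$, where $P\subseteq\{1,\dots,5n\}$ has at most $k$ elements, $\lambda\in\{0,1\}^P$, and $\tau$ is a bit string of length at most $b$. The number of messages is at most $(5en/m)^m2^{2m+1}<e^{14m}$.

By Hoeffding's inequality, a Hamming ball of radius $n/4$ in $\{0,1\}^n$ has at most $2^ne^{-n/8}$ elements. Choosing words greedily, starting with $1^n$, gives at least $e^{n/8}$ *codewords* at pairwise distance greater than $n/4$. Assign to each message its own codeword, different from $1^n$.

### 3.2 The decoder

Call $T=\{t_1<t_2<\cdots\}$ *alternating* if some concept takes the values $1,0,1,0,\dots$ along $T$. The empty set is alternating. For alternating $T$, define
$$\rho(T)(x)=|\{t\in T:t\le x\}|\bmod 2.\tag{2}$$

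If $T$ is not alternating, split its first $4n$ points into $n$ consecutive *blocks* of four. A concept *fails* a block if its values on the first two points of the block are not $(1,0)$. Its *reading* is the word in $\{0,1\}^n$ formed by its values on the third points of the blocks. The decoder proceeds as follows.

1. Choose the first concept that fails the fewest blocks.
2. Find the codeword nearest to its reading, and the corresponding message $(P,\lambda,\tau)$.
3. Apply $\rho_0$ to the set $\{t_p:p\in P\}$, the labels $t_p\mapsto\lambda(p)$, and the string $\tau$.

If any step is undefined, it returns the zero function.

### 3.3 The encoder

Let $(B,\ell)$ be a sample. Let $A$ consist of the points of $B$ whose label differs from the preceding label, with an imaginary $0$ before the first point. The labels along $A$ are $1,0,1,0,\dots$. Thus $A$ is alternating, and (2) gives $\rho(A)|_B=\ell$. If $|A|\le K$, send $A$.

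Suppose $|A|>K$. Choose $U$ and $\tau$ for this sample in the original scheme. Split $A\cup U$ into consecutive *windows* of 68 points, the last possibly shorter. Call a window *dirty* if it meets $U$. There are at most $k$ dirty windows and at least $n+k$ full windows. Choose $n$ full windows that are not dirty.

The set $T$ will consist of all points of all dirty windows, together with four points from each chosen window. In particular,
$$U\subseteq T\subseteq B,\qquad 4n\le|T|\le4n+68k\le5n.$$

Since $68=4\cdot17$ and only the last window can be short, each of the first $n$ blocks of $T$ either comes from one chosen window or lies in a dirty window. At most $17k$ blocks are of the second kind. Let $\mathcal W$ be the set of chosen windows that supply one of these $n$ blocks.

The positions of $U$ in $T$ and the block numbers of the windows in $\mathcal W$ do not depend on which four points we take. So we can already form the message consisting of the positions of $U$, their labels, and $\tau$. Let $w$ be its codeword.

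Each $W\in\mathcal W$ consists of 68 consecutive points of $A$. Before its last point it therefore contains 33 pairs
$$p_1<q_1<p_2<q_2<\dots<p_{33}<q_{33},\qquad \ell(p_j)=1,\quad\ell(q_j)=0.$$
Choose $j_W\in\{1,\dots,32\}$ uniformly, independently for each $W$. If $W$ supplies block $i$, take these four points:

- $p_{j_W}$ and $q_{j_W}$;
- the point of pair $j_W+1$ whose label is $w_i$;
- the last point of $W$.

From each remaining chosen window take any four points.

### 3.4 Correctness

For $c\in C$, let $e_c(W,j)$ be $1$ if $c$ disagrees with $\ell$ somewhere on pair $j$ of $W$, and $0$ otherwise. For fixed $c$, the variables
$$e_c(W,j_W+1)-e_c(W,j_W),\qquad W\in\mathcal W,$$
are independent and lie in $[-1,1]$. By telescoping, each has mean at most $1/32$. Hoeffding's inequality shows that
$$\sum_{W\in\mathcal W}e_c(W,j_W+1)\le\sum_{W\in\mathcal W}e_c(W,j_W)+\frac{3n}{32}\tag{3}$$
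fails with probability at most $e^{-n/512}=e^{-16m}$.

The class has at most $(68en/m)^m<e^{15m}$ traces on the union of the chosen windows. We can therefore fix the $j_W$ so that (3) holds for every $c\in C$.

Now suppose that $c$ fails at most $17k$ blocks. Then the sum on the right of (3) is at most $17k$. Allowing also for the blocks in dirty windows, we obtain
$$\operatorname{dist}(\text{reading of }c,\ w)\le34k+\frac{3n}{32}\le\frac n8.\tag{4}$$

This implies that $T$ is not alternating. Otherwise some concept would fail no block and have reading $1^n$, whereas $\operatorname{dist}(1^n,w)>n/4$. So the decoder follows steps 1–3.

A concept extending $\ell$ fails at most $17k$ blocks, and hence so does the concept chosen in step 1. By (4), step 2 recovers $w$. Step 3 returns $\rho_0(U,\ell|_U,\tau)$, which agrees with $\ell$ on $B$. This proves Theorem 1. ∎

## 4. A logarithmic entropy increment

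In the application of the next lemma, $\omega$ is a concept, $F$ specifies a way of replacing it, and $D(\omega,F)$ is the set of labels that the replacement changes.

**Lemma 4.** Let $r\ge7$ and $s\ge1$ be integers, and put $\delta=1/(128s)$. Let $(\Omega,\mu)$ and $(\mathcal F,Q)$ be finite probability spaces, and let $B$ be a finite nonempty set. Suppose the sets $D(\omega,F)\subseteq B$ satisfy
$$\Pr_{(\omega,F)\sim\mu\times Q}[y\in D(\omega,F)]\le\delta\qquad\text{for all }y\in B.\tag{5}$$
Put $D(\omega,\bot)=\emptyset$. Then at least one of the following holds.

**(i)** There are $F\in\mathcal F$ and a measure $\mu'\le\mu$ of total mass at least $1/10$ such that $\mu'\{\omega:y\in D(\omega,F)\}\le4^r/s$ for all $y\in B$.

**(ii)** There are $S\subseteq B$ with $|S|\le rs$ and a random pair $(\omega,F^*)\in\Omega\times(\mathcal F\cup\{\bot\})$ with $\omega\sim\mu$ such that $D^*=D(\omega,F^*)$ satisfies
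$$\Pr[y\in D^*]\le1/s\ \text{ for all }y\in B,\qquad H(D^*\cap S\mid\omega)\ge2^{-15}r-1.$$

The plan is to sample each pair $(\omega,F)$ at its own critical rate. At that rate it often escapes a small hitting set, while at a quarter of that rate it is often hit. Hitting sets for $r$ random subsamples then reveal $\Omega(r)$ information about the pair. The last step is in the spirit of the supersample arguments of [SZ].

*Proof.* Assume that $Q$ has full support. Write $z=(\omega,F)$, and let $\mathbb E_z$ denote expectation under $\mu\times Q$.

**Step 1: arrays and weights.** A *slot* is a word $v$ over $\mathbb Z_4$ whose length, or *level*, satisfies $r\le|v|\le J$. An *array* $\mathbf F=(F_v)$ has an independent $Q$-distributed entry in each slot. By (5) and the law of large numbers, we can fix $J>r$ so large that
$$\mathbb E\max_{y\in B}\ 4^{-J}\sum_{|v|=J}\mu\{\omega:y\in D(\omega,F_v)\}\le2\delta.\tag{6}$$

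An *allocation* $a$ assigns to each $z$ a distribution $a_z$ on $\{r,\dots,J+1\}$. Given $a$ and $\mathbf F$, define
$$u(\omega,v)=4^{-|v|}a_{(\omega,F_v)}(|v|),\qquad Z_\omega=\sum_v u(\omega,v),\qquad w(\omega,v)=\frac{u(\omega,v)}{\max\{1,Z_\omega\}}.$$
For fixed $\omega$, the terms of $Z_\omega$ are independent and lie in $[0,4^{-r}]$, and $\mathbb EZ_\omega\le1$. Hence $\operatorname{Var}Z_\omega\le4^{-r}$, and
$$\mathbb E\sum_v\bigl(u(\omega,v)-w(\omega,v)\bigr)=\mathbb E(Z_\omega-1)^+\le2^{-r}.\tag{7}$$

Call $S\subseteq B$ a *cover* for $(a,\mathbf F)$ if $|S|\le s$ and, for every $y\in B$,
$$\sum_{\omega,v}\mu(\omega)w(\omega,v)\,\mathbf 1\bigl[D(\omega,F_v)\cap S=\emptyset,\ y\in D(\omega,F_v)\bigr]\le\frac1s.\tag{8}$$
A cover always exists. Starting from the empty set, repeatedly add a point that violates (8). Each addition hits new pairs $(\omega,v)$ of total weight more than $1/s$, and all pairs together have weight at most $1$.

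**Step 2: critical levels.** A *rule* $\pi$ assigns to each array a distribution on the subsets of $B$ of size at most $s$. We require this distribution to be unchanged when entries within a level are permuted. For $z=(\omega,F)$ and $r\le j\le J$, define
$$p_z(j)=\Pr[D(z)\cap S\ne\emptyset\mid F_v=F],\qquad\text{where }S\sim\pi(\mathbf F)\text{ and }|v|=j.$$
This does not depend on the choice of $v$. Set $p_z(r-1)=1$ and $p_z(J+1)=0$. Call $j\in\{r,\dots,J+1\}$ *critical* for $z$ if
$$p_z(j-1)\ge\tfrac12\ge p_z(j).$$
Every $z$ has a critical value.

Map $(a,\pi)$ to the set of pairs $(a',\pi')$ such that

- each $a'_z$ is supported on the values critical for $z$ under $\pi$;
- each $\pi'(\mathbf F)$ is supported on the covers for $(a,\mathbf F)$.

The domain is a finite product of simplices. Each image is convex. It is also nonempty, because permuting entries within a level does not change the set of covers. The graph is closed, because criticality and (8) are weak inequalities between continuous functions. Kakutani's theorem gives a fixed point $(a,\pi)$, which we use from now on.

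Put $\alpha_j=\mathbb E_z a_z(j)$. If $a_z(J+1)>0$, then $p_z(J)\ge1/2$. So (6) and a union bound over the points of $S$ give
$$\alpha_{J+1}\le2\,\mathbb E_z p_z(J)\le4s\delta=1/32.$$

Suppose that $\alpha_r\ge1/4$. By criticality and (7),
$$\mathbb E\sum_\omega\sum_{|v|=r}\mu(\omega)w(\omega,v)\mathbf 1[D(\omega,F_v)\cap S=\emptyset]\ge\frac{\alpha_r}2-2^{-r}>\frac1{10}.$$
Thus there are an array, a cover $S$ for it, and a slot $v$ of level $r$ such that
$$\mu'(\omega)=4^r\mu(\omega)w(\omega,v)\mathbf 1[D(\omega,F_v)\cap S=\emptyset]$$
has mass at least $1/10$. We have $\mu'\le\mu$, and (8) gives (i) with $F=F_v$.

We may therefore assume that
$$\sum_{j=r+1}^J\alpha_j\ge\frac12.\tag{9}$$

**Step 3: subsampling.** Draw $\mathbf F$ and $S_0\sim\pi(\mathbf F)$. For each $i=1,\dots,r$, do the following with fresh randomness.

- For every slot $v$ of level less than $J$, choose an independent uniform $\sigma_i(v)\in\mathbb Z_4$. Call the child $v\sigma_i(v)$ *$i$-selected*, and put $F^i_v=F_{v\sigma_i(v)}$.
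- Fill level $J$ of $\mathbf F^i$ with fresh independent samples from $Q$.
- Draw $S_i\sim\pi(\mathbf F^i)$.

Conditional on $\sigma_i$, the array $\mathbf F^i$ has the same law as $\mathbf F$. Let $\mathcal G$ denote all the randomness so far.

Now draw $\omega\sim\mu$ independently of $\mathcal G$. Let $V$ equal a slot $v$ of level greater than $r$ with probability
$$w(\omega,v)\mathbf 1[D(\omega,F_v)\cap S_0=\emptyset],$$
and let $V=\bot$ with the remaining probability. Put $F^*=F_V$, where $F_\bot=\bot$, and define
$$D^*=D(\omega,F^*),\qquad h_i=\mathbf 1[D^*\cap S_i\ne\emptyset].$$
If $V=v'e$ with $e\in\mathbb Z_4$, put $\xi_i=\sigma_i(v')-e$, so that $\xi_i=0$ exactly when $V$ is $i$-selected. If $V=\bot$, let the $\xi_i$ be fresh independent uniform symbols. The $\sigma_i$ are independent of $(\mathbf F,S_0,\omega,V)$, so $\xi=(\xi_1,\dots,\xi_r)$ is uniform on $\mathbb Z_4^r$.

**Step 4: $h_i$ carries information about $\xi_i$.** Given that $v$ is not $i$-selected, $S_i$ is independent of $F_v$ and has its unconditional law. Using $w\le u$ and then (5), we obtain
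$$\Pr[h_i=1,\ \xi_i\ne0]\le\mathbb E_z\Pr[D(z)\cap S_i\ne\emptyset]\le s\delta=\frac1{128}.\tag{10}$$

Next fix $z=(\omega,F)$ and a slot $v$ of level $j>r$ with $a_z(j)>0$. Condition on $F_v=F$ and on $v$ being $i$-selected. Let $A$ be the set of the other $i$-selected slots. Each slot belongs to $A$ with probability at most $1/4$. Put
$$f=\Pr[D(z)\cap S_0=\emptyset\mid\mathbf F],\qquad g=\Pr[D(z)\cap S_i\ne\emptyset\mid\mathbf F,\sigma_i].$$
For each fixed $\sigma_i$, the means of $f$ and $g$ are $1-p_z(j)\ge1/2$ and $p_z(j-1)\ge1/2$. Moreover, $g$ depends only on the entries in $A$ and has variance at most $1/4$. By Cauchy–Schwarz,
$$\mathbb E[fg\mid\sigma_i]=\mathbb E[f_Ag\mid\sigma_i]\ge\tfrac14-\tfrac12\sqrt{\operatorname{Var}(f_A)}.$$
By (1), $\mathbb E_A\operatorname{Var}(f_A)\le1/16$, and so $\mathbb E[fg]\ge1/8$. The sets $S_0$ and $S_i$ are independent given $(\mathbf F,\sigma_i)$. Under our conditioning, therefore, $D(z)$ misses $S_0$ and meets $S_i$ with probability at least $1/8$.

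Each slot of level greater than $r$ is $i$-selected with probability $1/4$. Sum over the slots, replacing $w$ by $u$ at the cost given in (7). By (9),
$$\Pr[h_i=1,\ \xi_i=0]\ge\frac14\cdot\frac18\sum_{j=r+1}^J\alpha_j-2^{-r}\ge\frac1{128}.\tag{11}$$
From (10) and (11),
$$\Pr[h_i=1,\xi_i=0]-\Pr[h_i=1]\Pr[\xi_i=0]\ge\frac34\cdot\frac1{128}-\frac14\cdot\frac1{128}=2^{-8}.$$
Pinsker's inequality now gives $I(h_i;\xi_i)\ge2^{-15}$, that is,
$$H(\xi_i\mid h_i)\le\ln4-2^{-15}.\tag{12}$$

**Step 5: the entropy bound.** Given $(\mathcal G,\omega)$, draw an independent copy $(V',\xi')$ of $(V,\xi)$. The probability that $V$ and $V'$ are slots with the same parent is at most $4\cdot4^{-(r+1)}=4^{-r}$. Conditional on any other value of $(V,V')$, and averaging over the $\sigma_i$, the vectors $\xi$ and $\xi'$ are independent and uniform. Hence $\Pr[\xi=\xi']\le2\cdot4^{-r}$. By Jensen's inequality,
$$H(\xi\mid\mathcal G,\omega)\ge-\ln\Pr[\xi=\xi']\ge r\ln4-1.$$
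With $h=(h_1,\dots,h_r)$, inequality (12) yields
$$\begin{aligned}
H(h\mid\mathcal G,\omega)&\ge H(\xi\mid\mathcal G,\omega)-H(\xi\mid h,\mathcal G,\omega)\\
&\ge r\ln4-1-\sum_{i=1}^rH(\xi_i\mid h_i)\ \ge\ 2^{-15}r-1.
\end{aligned}$$
Fix a value of $\mathcal G$ for which $H(h\mid\omega)\ge2^{-15}r-1$, and put $S=S_1\cup\dots\cup S_r$. We still have $\omega\sim\mu$, and $h$ is a function of $D^*\cap S$. Since $S_0$ is a cover, (8) gives $\Pr[y\in D^*]\le1/s$ for every $y$. This proves (ii). ∎

## 5. Proof of Theorem 2

For finite $T\subseteq X$ and $c\in C$, let $c^T$ be the first concept agreeing with $c$ on $T$. Following [Cai+], define the *pool*
$$\mathcal H(T)=\{c^T:c\in C\}.$$
It has at most $(|T|+1)^d$ members.

Fix a sample $(B,\ell)$. The empty sample is trivial, so assume $B\ne\emptyset$. For a finitely supported distribution $\mu$ on $C$, put
$$\operatorname{err}(\mu)=\max_{y\in B}\mu\{c:c(y)\ne\ell(y)\}.$$

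**Proposition 5.** There are $T\subseteq B$ with $|T|=O(d^2\log2d)$ and a distribution on $\mathcal H(T)$ with error at most $1/4$.

*Proof.* Let $r$ be the least integer with $r\ge2^{16}$ and $4^r\ge2^{20}d$. Put
$$t=4^r,\qquad s=100t,\qquad\delta=\frac1{128s}.$$
Then $t=O(d)$ and $r=O(\log2d)$. The net size for this $\delta$ is $M=O(d^2\log2d)$.

For $i=0,1,\dots,t$, we try to construct $T_i\subseteq B$ and a finitely supported distribution $\mu_i$ on $C$ such that
$$|T_i|\le irs,\qquad\operatorname{err}(\mu_i)\le i/s,\qquad H_{c\sim\mu_i}(c|_{T_i})\ge2^{-16}ri.\tag{13}$$
Start with $T_0=\emptyset$ and a point mass at a concept extending $\ell$.

Suppose (13) holds for some $i<t$. Let $\mathcal F$ consist of the subsets of $B$ of size at most $M$, and put
$$D(c,F)=\{y\in B:c(y)\ne c^{T_i\cup F}(y)\}.$$
For every distribution $\nu$ on $B$, the net theorem gives $F\in\mathcal F$ with $\nu(D(c,F))\le\delta$ for all $c$. As in [MY], the minimax theorem then gives a distribution $Q$ on $\mathcal F$ satisfying (5) with $\mu=\mu_i$. Apply Lemma 4.

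In case (i), normalize $\mu'$ and push it forward under $c\mapsto c^{T_i\cup F}$. The result is a distribution on $\mathcal H(T_i\cup F)$ with error at most
$$10\left(\frac is+\frac ts\right)\le\frac15.$$
Since $|T_i\cup F|\le100rt^2+M=O(d^2\log2d)$, the proposition follows.

In case (ii), write the random pair as $(c,F^*)$. Put $c^*=c^{T_i\cup F^*}$, or $c^*=c$ if $F^*=\bot$. Let $\mu_{i+1}$ be the law of $c^*$, and let $T_{i+1}=T_i\cup S$. The first two bounds in (13) hold for $i+1$. For the third, note that $c^*|_{T_i}=c|_{T_i}$, so
$$\begin{aligned}
H(c^*|_{T_{i+1}})&=H(c|_{T_i})+H(c^*|_S\mid c|_{T_i})\\
&\ge H(c|_{T_i})+H(D^*\cap S\mid c)\\
&\ge H(c|_{T_i})+2^{-16}r.
\end{aligned}$$

Case (ii) cannot occur in all $t$ rounds. If it did, then $|T_t|+1\le100rt^2+1\le t^3$, and (13) together with the Sauer–Shelah lemma would give
$$16dr\le2^{-16}rt\le d\ln(t^3)<5dr,$$
a contradiction. ∎

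It remains to turn the pool into a scheme. As in [Cai+], we use multiplicative weights, here in the form of the weighted majority algorithm [LW94].

Take $T$ from Proposition 5 and give every member of $\mathcal H(T)$ weight $1$. While the weighted majority vote, with ties resolved to $0$, errs at some point of $B$, pick such a point and halve the weight of every concept that errs there.

Each update multiplies the total weight by at most $3/4$. On the other hand, averaging over the distribution in Proposition 5 shows that some member of the pool errs in at most $q/4$ of the first $q$ updates. Therefore
$$2^{-q/4}\le|\mathcal H(T)|\,(3/4)^q.$$
The process thus stops after at most $7\log_2|\mathcal H(T)|=O(d\log2d)$ updates, and the final vote agrees with $\ell$ on $B$.

Retain $T$ and the update points, with their labels. For each update, record the position of its point in the retained set and one bit saying whether that point belongs to $T$. The decoder can then recover $T$, replay the updates, and return the final vote. This is a $(k,b)$-scheme with $k=O(d^2\log2d)$ and $b=O(d\log^22d)$. Theorem 1 converts it into an unlabeled scheme of size $O(d^2\log2d)$. ∎

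## 6. Unlabeled schemes cannot always be proper

Chernikov's schemes always reconstruct a member of $C$. This cannot be required of unlabeled schemes, whatever their size.

Let $X$ consist of the 35 four-element subsets of $\{1,\dots,8\}$ that contain $1$, and let $C=\{c_1,\dots,c_8\}$, where $c_i(x)=\mathbf 1[i\in x]$. Every pair $\{x,y\}\subseteq X$ is shattered. In any unlabeled scheme, its four subsets must therefore decode to four different functions. In particular $\rho(\{x\})\ne\rho(\{y\})$, so $\rho$ takes at least 35 values, while $|C|=8$.
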